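# Optimal deterministic local sorting, and set maxima in O(n log log n) comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the set maxima problem we are given m subsets of an n-element set with an unknown linear order, and must find the maximum of each. Local sorting is the case in which the subsets are the edges of a graph. Optimal randomized algorithms for both problems have been known since the early 1990s, but the general deterministic bounds have remained essentially trivial.

We settle the deterministic comparison complexity of local sorting: for every graph it is Θ(Σ_v log(1 + deg v)). For set maxima with m = n, we improve O(n log n) to O(n log log n). We obtain optimal bounds when m ≤ n/log n or m ≥ n log^ε n. The main set maxima bound follows from a general theorem: the optimal vertex of any submodular base polytope with N vertices can be found with O(log N + n log log n) comparisons.

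## 1. Introduction

Throughout, X is a set of n elements with an unknown linear order <. An algorithm may compare any two elements. As is standard for these problems, we count only comparisons, in the worst case. All other computation is free. Logarithms are binary, and bounds involving log log n assume n ≥ 4.

### Previous results

Graham, Yao and Yao [9] introduced set maxima in 1980. Goddard, Kenyon, King and Schulman [8] gave optimal *randomized* algorithms for set maxima and local sorting, using O(n log(2 + m/n)) expected comparisons. Pettie and Ramachandran [18] reduced the number of random bits to polylogarithmic and listed the deterministic complexity as unresolved.

Efficient deterministic algorithms are known for special set systems. These include paths in a tree (Komlós [15]), hyperplanes of projective spaces (Bar-Noy, Motwani and Naor [3]), and systems arising from certain matroids (Liberatore [16]). See [5] for a survey.

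In general, to our knowledge, the best deterministic bounds were the trivial ones:

- O(min{m, n log n}) for local sorting;
- O(n log min{m + 1, n}) for set maxima, by sorting, in batches if m is small.

Banerjee and Richards [2] discuss the open problem of achieving o(n log n) for set maxima, and single out the hypercube as an obstacle.

Khanna, Putterman and Song [14] recently proved that minimum spanning trees can be found with linearly many deterministic comparisons; we rely on Zadeh's account [19], which also improves the constant. This settles the minimum-weight basis problem for graphic matroids. For general matroids of rank r, we know of no earlier deterministic bound better than O(n log(r + 1)).

### New results

All algorithms below are deterministic.

**Theorem 1 (local sorting).** For every graph G on X, the number of comparisons necessary and sufficient to determine the order of the endpoints of every edge is

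$$\Theta\Big(\sum_{v\in X}\log(1+\deg v)\Big).$$

In particular, O(n log(1 + 2m/n)) comparisons suffice for m edges.

The constants are absolute, so the algorithm is optimal on each individual graph.

Let f: 2^X → ℝ be a known submodular function with f(∅) = 0. The *greedy vector* of the order < is

$$v(x)=f(\{y:y\le x\})-f(\{y:y<x\}).$$

Let N(f) be the number of distinct greedy vectors over all linear orders. These vectors are the vertices of the base polytope of f [6]. Finding v requires at least log N(f) comparisons.

**Theorem 2.** For every such f, the greedy vector can be found with O(log N(f) + n log log n) comparisons.

**Theorem 3.**

- (a) Set maxima can be solved with O(n log(2 + m/n) + n log log n) comparisons, and also with O(n + m log m) comparisons.
- (b) The minimum-weight basis of any known matroid with n elements and rank r ≥ 1 can be found with O(min{n log log n, n + r log r}) comparisons.
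- (c) Whether < extends a given partial order, the problem of [13], can be decided with O(n log log n) comparisons.

For set maxima and local sorting, the results compare as follows. Here ε > 0 is any constant.

| Problem | Previous deterministic bound | This paper | Optimal? |
|---|---|---|---|
| Local sorting, m ≥ n | O(min{m, n log n}) | O(n log(2m/n)) | yes |
| Set maxima, 2 ≤ m ≤ n/log n | O(n log m) | O(n) | yes |
| Set maxima, m = n | O(n log n) | O(n log log n) | open |
| Set maxima, n log^ε n ≤ m ≤ n² | O(n log n) | O(n log(m/n)) | yes |

The lower bound in the second row comes from the single set X. Those in the first and last rows follow from Theorem 1, applied to disjoint cliques of size Θ(m/n).

### Ideas and credit

A related work is that of Afshani et al. [1] on fragile complexity, which asks how often each individual element must be compared. Their deterministic selection algorithm has three steps:

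1. Use a few comparisons per element, along expanders, to obtain a small set of pivots that is good for every input.
2. Spend the expensive sorting work only on the pivots.
3. Compare every other element with O(1) pivots.

Section 3 has a similar structure, but each element needs its own pivots, suited to its own neighbours. Where they use expanders, we use a sample that works for all orders at once. We obtain it by the double-sampling argument for ε-nets [10]. Kane, Lovett and Moran [12] have also used uniform convergence to derandomize decision trees.

In Sections 4 and 5, we compare an element only when its known range contains the current pivot, and charge all its comparisons to a single point of the order. The search rule combines Fredman's weighted insertion [7] with multiplicative weights [17]. The selection rule comes from computing under interval uncertainty [11].

## 2. A counting lemma

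The case t_i = 1 of the next lemma is Fredman's bound on the number of outcomes of set maxima (see [9]).

**Lemma 4.** Fix multisets S_1, …, S_m of elements of X, and integers 0 ≤ t_i ≤ |S_i| with sum t. For a linear order, let T_i consist of the t_i smallest entries of S_i. Let c(x) be the total multiplicity of x in T_1, …, T_m.

Then c determines (T_1, …, T_m). Hence, as the order varies, this tuple takes at most $\binom{t+n}{n}$ values.

*Proof.* Suppose that orders π and π′ give tuples (T_i) and (T′_i) with the same c. Weight each element by its rank in π. The two tuples then have the same total weight. But T_i is the unique lightest sub-multiset of S_i of size t_i. So T′_i = T_i for every i.

Finally, c is a nonnegative integer vector with n coordinates and sum t, which gives the count. ∎

## 3. Local sorting

Call a pair *decided* if its order follows by transitivity from the comparisons made so far. A *weighting* μ assigns nonnegative weights to ordered pairs of distinct elements. Write |μ| for its total weight. Theorem 1 will follow from this proposition.

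**Proposition 5.** For every known weighting μ on an n-element set, O(n) comparisons suffice to leave undecided pairs of total weight at most |μ|/2.

### 3.1 A sample that works for every order

Given a linear order, a set E of ordered pairs *covers* (x, y) if some (x, h) ∈ E satisfies x < h ≤ y or y ≤ h < x.

**Lemma 6.** For every ε ∈ (0, 1) there is a constant K with the following property. For every weighting μ there is a set E ⊆ supp μ, with |E| ≤ Kn, such that *for every linear order* the pairs not covered by E have weight at most ε|μ|.

*Proof.* We may assume |μ| = 1. Let K ≥ 8/ε be an integer, and put s = Kn. Draw e_1, …, e_{2s} independently from μ, and let E = {e_1, …, e_s}. Let 𝓑 be the event that E fails for some order. We show that Pr[𝓑] < 1 when K is large.

Call I ⊆ [2s] *inner* if there is a linear order in which the following holds: whenever i ∈ I and {e_j} covers e_i, also j ∈ I. For any order, the indices of the pairs e_i not covered by E form an inner set. This set is disjoint from [s], because every pair covers itself.

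Let 𝓐 be the event that some inner set of size at least εs/2 is disjoint from [s]. If 𝓑 occurs, fix a failing order that depends only on e_1, …, e_s. Each of e_{s+1}, …, e_{2s} is then uncovered independently with probability greater than ε. Since εs ≥ 8, Chebyshev's inequality shows that at least εs/2 of them are uncovered with probability at least 1/2. Thus Pr[𝓑] ≤ 2 Pr[𝓐].

Now fix the sequence e_1, …, e_{2s} and count its inner sets. Put

$$M=\binom{2s+n}{n}\le \big(3(2K+1)\big)^n.$$

An order specifies which endpoint of each e_i is smaller. By Lemma 4, there are at most M possibilities for this information. Given it, each x has two multisets of partners h, taken from the sampled pairs (x, h): its larger partners and its smaller partners.

For each x, an inner set selects some number of the smallest of its larger partners. These n numbers can be chosen in at most M ways. Given the numbers, the selected entries can be chosen in at most M ways, by Lemma 4. The same two bounds apply to the smaller partners, with the order reversed.

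An inner set contains all copies of a pair or none, so these choices determine it. Hence there are at most M⁵ inner sets.

The sequence is exchangeable, so in computing Pr[𝓐] we may replace [s] by a uniformly random s-subset of [2s]. Such a subset avoids a fixed set I with probability at most 2^{−|I|}. Therefore

$$\Pr[\mathcal B]\le 2\Big(\big(3(2K+1)\big)^5\,2^{-\varepsilon K/2}\Big)^n.$$

This is less than 1 once K is large enough in terms of ε. ∎

A suitable E can be found by exhaustive search, without comparing any input elements.

### 3.2 Two pivots for each element

**Lemma 7.** Given a weighting μ, O(n) comparisons suffice to find a set R ⊆ X and partial functions a, b: X → R such that:

1. |R| ≤ n/8, and each element of R is the second entry of some pair in supp μ.
2. The relations a(x) < x and x < b(x), where defined, have been established by direct comparisons.
3. Apart from *exceptional* pairs of total weight at most |μ|/16, every pair (x, y) has been compared directly, or satisfies y < a(x), or satisfies y > b(x).

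*Proof.* If n < 8, compare all pairs and take R = ∅. Otherwise, put t = 80 and ε = 1/(32t).

For i = 1, …, t, obtain E_i from Lemma 6, applied to μ with the weights of E_1 ∪ … ∪ E_{i−1} set to zero. The sets E_i are disjoint, and their union E has O(n) pairs. Compare all pairs in E.

Call h a partner of x if (x, h) ∈ E. If x has at least t larger partners, let B(x) be the t smallest of them. If x has at least t smaller partners, let A(x) be the t largest of them. Finding all these sets takes at most t|E| = O(n) comparisons.

Apart from weight at most tε|μ| = |μ|/32, every pair (x, y) ∉ E is covered by each E_i. For such a pair, t distinct partners of x lie strictly between x and y. If x < y, then B(x) is defined and lies entirely below y. If y < x, then A(x) is defined and lies entirely above y.

The sets A(x) and B(x) are now known. A uniformly random subset R_0 ⊆ X of size ⌊n/8⌋ ≥ n/16 misses a given t-set with probability at most (15/16)^t < 1/64.

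Call x *missed* if A(x) or B(x) is defined and disjoint from R_0. By averaging, some R_0 makes the total weight of pairs (x, y) with x missed at most |μ|/32. We can find such an R_0 without further comparisons.

Choose a(x) ∈ A(x) ∩ R_0 and b(x) ∈ B(x) ∩ R_0 whenever possible. Let R be the set of chosen elements. The exceptional weight is at most |μ|/32 + |μ|/32. ∎

### 3.3 Proof of Proposition 5

If n < 8, compare all pairs. Otherwise, perform the following three steps. When forming a new weighting, add up all contributions to the same pair, and omit pairs with equal or undefined entries.

1. Apply Lemma 7 to μ, obtaining R, a and b.
2. Let each (x, y) contribute μ(x, y) to both (y, a(x)) and (y, b(x)). This defines a weighting μ′ with |μ′| ≤ 2|μ|. Apply Lemma 7 to μ′, obtaining a′ and b′. By property 1, their values lie in R.
3. Let each (x, y) contribute μ(x, y) to both (b′(y), a(x)) and (a′(y), b(x)). This defines a weighting μ″ on R with |μ″| ≤ 2|μ|. Apply the proposition recursively on R four times, each time to the part of μ″ that is still undecided.

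Set aside a pair (x, y) if any of the following holds:

- it is exceptional in step 1;
- it contributes to an exceptional pair in step 2;
- it contributes to a pair left undecided in step 3.

The weight set aside is at most

$$\frac{|\mu|+|\mu'|+|\mu''|}{16}\le\frac5{16}|\mu|.$$

We claim that every other pair (x, y) is decided. Suppose it was not compared directly. By symmetry, assume y < a(x) < x.

If y was compared directly with a(x), we are done. Otherwise, since (y, a(x)) is not exceptional in step 2, either a(x) < a′(y) or a(x) > b′(y). The first is impossible, because a′(y) < y < a(x). Thus

$$y<b'(y)<a(x)<x.$$

The outer relations were established directly, and the middle one was decided in step 3. This proves the claim.

Let D(n) be the worst-case cost on at most n elements. For an absolute constant C, we have D(n) ≤ Cn + 4D(⌊n/8⌋). Hence D(n) ≤ 2Cn. ∎

### 3.4 Proof of Theorem 1

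*Upper bound.* Let V_i be the set of vertices of degree at least 2^i. Perform stages i = ⌊log n⌋, …, 0. We maintain the invariant that, after stage i, at most 2^i|V_i| edges inside V_i are undecided.

Before stage i, at most 2^{i+1}|V_{i+1}| edges inside V_{i+1} are undecided. This holds at the first stage because V_{i+1} is then empty. Every other edge inside V_i has an endpoint in V_i ∖ V_{i+1}, and that endpoint has degree less than 2^{i+1}. So at most 2^{i+1}|V_i| edges inside V_i are undecided.

Orient these edges arbitrarily, give each weight 1, and apply Proposition 5 on V_i. This establishes the invariant.

After stage 0, compare the at most |V_0| remaining edges directly. The total cost is

$$O\Big(\sum_i |V_i|\Big)=O\Big(\sum_v\log(1+\deg v)\Big).$$

By concavity, the last sum is at most n log(1 + 2m/n).

*Lower bound.* This bound is known (see [8]); we include the short proof. Every acyclic orientation of G is a possible answer. Let 𝒪 be the set of these orientations.

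Add the vertices one at a time, and suppose that v has b_v neighbours among the earlier vertices. Every acyclic orientation of the earlier graph extends in at least 1 + b_v ways, by inserting v into a topological order. Hence |𝒪| ≥ Π_v (1 + b_v).

If the vertices are added in random order, b_v is uniform on {0, …, deg v}. Taking expectations and using k! ≥ k^{k/2}, we get

$$\log|\mathcal O|\ge\sum_v\frac{\log((1+\deg v)!)}{1+\deg v}\ge\frac12\sum_v\log(1+\deg v).$$

Any algorithm needs at least log |𝒪| comparisons in the worst case. ∎

## 4. Lazy selection

For the analysis, identify each element with its rank in {1, …, n}. Add sentinels 0 and n + 1, with which comparisons are free.

We maintain a sorted list Q, which initially contains only the sentinels. A *gap* is the open real interval between two consecutive members of Q.

Each element x has known bounds ℓ(x), u(x) ∈ Q, initially the sentinels. If x ∈ Q, then ℓ(x) = u(x) = x. Otherwise x lies in the open interval J(x) = (ℓ(x), u(x)).

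All comparisons in this section are made by the following operation.

> **Touch(x)**, for x ∉ Q. Choose a gap (g, g′) ⊆ J(x), and compare x with g and g′.
> - If x < g, set u(x) = g.
> - If x > g′, set ℓ(x) = g′.
> - Otherwise, insert x into Q between g and g′.

The interval J(x) changes only when x is touched. Each touch either strictly shrinks J(x) or inserts x. So every sequence of touches is finite, however the gaps are chosen.

**Lemma 8.** Let Y ⊆ X and 1 ≤ j ≤ |Y|. Using only touches, we can find the j-th smallest element q of Y and the set {x ∈ Y : x ≤ q}. Every touched element x lies in Y and satisfies ℓ(x) ≤ q ≤ u(x) just before the touch.

*Proof.* Let ℓ\* be the j-th smallest of the values ℓ(x) for x ∈ Y, counted with multiplicity. Define u\* likewise from the values u(x). Both are known because Q is sorted, and ℓ\* ≤ q ≤ u\*.

Suppose that ℓ\* < u\*. At least j elements of Y have ℓ(x) ≤ ℓ\*, and at most j − 1 have u(x) < u\*. So some x ∈ Y satisfies ℓ(x) ≤ ℓ\* < u\* ≤ u(x). This x is not in Q. Touch it, recompute ℓ\* and u\*, and repeat.

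Eventually ℓ\* = u\*, and then q is a known member of Q. Now touch elements x ∈ Y with ℓ(x) < q < u(x) until none remain. The required set is {x ∈ Y : u(x) ≤ q}. ∎

The next lemma says how to choose the gaps. Touches are few whenever, in hindsight, they can be explained by a few points of the order and a short description of which element belongs to which point.

**Lemma 9.** Let 𝓕 be a known nonempty family of functions X → [k]. There is a rule for choosing gaps with the following guarantee.

Consider any run, that is, any adaptively chosen sequence of touches. Suppose there exist φ ∈ 𝓕 and points c_1, …, c_k ∈ {1/2, 3/2, …, n + 1/2} such that

$$c_{\varphi(x)}\in J(x)\quad\text{just before every touch of }x.\tag{$*$}$$

Then the run contains O(n + k log k + log |𝓕|) touches.

The function φ and the points c_i may depend on the whole run. The algorithm does not know them.

*Proof.* Close 𝓕 under permutations of [k], which multiplies its size by at most k!. We may then assume c_1 ≤ … ≤ c_k.

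*Experts.* An *expert* consists of a function ψ in the enlarged family, a word in {left, right, split}^n, and a list of k numbers from [k]. The number of experts is

$$M\le |\mathcal F|\cdot k!\cdot3^n\cdot k^k.$$

Each expert keeps tokens 1, …, k in the gaps of Q. Initially all tokens are in the only gap. When the j-th insertion divides a gap, the expert moves the tokens in that gap according to the j-th letter of its word:

- *left* or *right*: all these tokens go to that side;
- *split*: the expert reads the next unused number i in its list, sends the tokens numbered at most i to the left, and sends the others to the right. If the list is exhausted, all go left.

For the run in question, some expert has ψ = φ and always keeps token i in the gap containing c_i, for every i. Indeed, it needs the letter *split* only when both sides receive tokens. Each such event increases the number of occupied gaps, so there are at most k − 1 of them. Call this expert *correct*.

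*The rule.* Initially every expert has weight 1. When x is touched, each expert predicts the gap holding its token ψ(x).

Choose a weighted median of the predictions that lie inside J(x). If there are none, choose any gap in J(x). The predictions inside J(x) strictly to the left of the chosen gap then carry at most half of the total weight, and so do those strictly to the right.

After the touch, if x was not inserted, triple the weight of every expert whose prediction lies inside the new J(x).

*Analysis.* At most half of the total weight is tripled, so each touch at most doubles the total weight.

Consider a touch of x that is not the last touch of x. By (∗), the new J(x) contains c_{φ(x)}. Its endpoints are in Q, so it contains the correct expert's predicted gap. Thus the correct expert's weight is tripled in all but at most n touches.

If the run has T touches, then 3^{T−n} ≤ 2^T M. Hence T = O(n + log M), which is the stated bound. ∎

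By reversing the order, we may work with set *minima* from now on.

**Proposition 10.** The minimum-weight basis of a matroid of rank r ≥ 1 can be found with O(n + r log r) comparisons. The minima of m nonempty sets can be found with O(n + m log m) comparisons.

*Proof.* For i = 1, 2, …, use Lemma 8 to find q_i = min Y_i, stopping when Y_i is empty. The sets Y_i are defined as follows.

- For a matroid, Y_i is the set of elements not spanned by q_1, …, q_{i−1}. This is the greedy algorithm, and it takes r steps.
- For set minima, Y_i is the union of the sets that contain none of q_1, …, q_{i−1}. The minimum of each set is the first q_i that it contains. There are at most r := min{m, n} steps.

In both cases the sets Y_i are nested, so the q_i increase.

Let φ(x) be the last i with x ∈ Y_i, or 1 if there is none. The sequence q_1, q_2, … determines φ. So φ belongs to a known family of at most (n + 1)^r functions X → [r].

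Put c_i = q_i + 1/2, and choose any unused c_i arbitrarily. If x is touched in step i, then i ≤ φ(x), and Lemma 8 gives

$$\ell(x)\le q_i\le q_{\varphi(x)}\le x<u(x).$$

Thus (∗) holds. By Lemma 9, the cost is O(n + r log n). This is O(n + r log r), because r log(n/r) = O(n). ∎

## 5. Proof of Theorems 2 and 3

The algorithm repeatedly splits a set at its median and separates the result into independent parts. Done directly, this can cost Θ(n log n) comparisons. We carry out the splits lazily and show that Lemma 9 applies with a small family 𝓕.

### 5.1 Tight sets

We first recall some standard facts [4, 6]. Let v be the greedy vector of the unknown order, and write v(A) = Σ_{x∈A} v(x). By submodularity,

$$v(A)\le\sum_{x\in A}\Big(f(\{y\in A:y\le x\})-f(\{y\in A:y<x\})\Big)=f(A).$$

Call A *tight* if v(A) = f(A). Every prefix of < is tight. If A and B are tight, then

$$v(A\cup B)+v(A\cap B)=f(A)+f(B)\ge f(A\cup B)+f(A\cap B),$$

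so A ∪ B and A ∩ B are tight.

Write y ≼ x if every tight set containing x also contains y. This relation depends only on f and v. It is reflexive and transitive. Since prefixes are tight, y ≼ x implies y ≤ x. So ≼ is a partial order.

The tight sets are exactly the down-sets of ≼. Indeed, every tight set is a down-set by definition. Conversely, each set {y : y ≼ x} is an intersection of tight sets, and every down-set is a union of such sets.

The *components* of Y ⊆ X are the connected components of the comparability graph of ≼ restricted to Y.

**Lemma 11.** Suppose A and Y are disjoint, and both A and A ∪ Y are tight.

1. For every q, the set A ∪ {x ∈ Y : x ≤ q} is tight.
2. If Z is a union of components of Y, then A ∪ Z is tight.
3. The components of Y can be computed from f, A and Y without comparisons.

*Proof.* The set in (1) equals A ∪ ((A ∪ Y) ∩ {x : x ≤ q}), so it is tight.

For Z ⊆ Y, the set A ∪ Z is a down-set exactly when no element of Y ∖ Z lies below an element of Z in ≼. Therefore Z is a union of components if and only if both A ∪ Z and A ∪ (Y ∖ Z) are tight. This proves (2).

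The v-values of these two sets sum to f(A) + f(A ∪ Y). Since v ≤ f, both sets are tight if and only if

$$f(A\cup Z)+f(A\cup(Y\setminus Z))=f(A)+f(A\cup Y).$$

This condition involves only f, A, Y and Z, which proves (3). ∎

### 5.2 The algorithm

Put h = ⌈log n⌉. We may assume n > h², since otherwise n is bounded and we can sort X. Call a set *large* if it has more than h² elements, and *small* otherwise.

We maintain a partition of X into an ordered list of *blocks*. The invariant is that the union of every initial segment of this list is tight.

1. Start with the components of X, in any order.
2. While there is a large block Y, do the following.
   - Use Lemma 8 to find its ⌊|Y|/2⌋-th smallest element q_Y, together with Y⁻ = {x ∈ Y : x ≤ q_Y} and Y⁺ = Y ∖ Y⁻.
   - Replace Y by the components of Y⁻, followed by the components of Y⁺.
3. Sort each remaining block by mergesort, and concatenate the sorted blocks. Output the greedy vector of the resulting order.

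All applications of Lemma 8 share the same list Q and the same bounds ℓ, u.

By Lemma 11, the invariant is preserved and the components cost no comparisons. By Lemma 11(1), every prefix of the final order is tight for v. So the greedy vector of that order is v, and the algorithm is correct.

Step 3 costs O(n log h) = O(n log log n) comparisons. It remains to bound step 2.

### 5.3 Describing the large blocks

The blocks that ever occur form a forest. The children of a large block Y are its *lower children*, the components of Y⁻, and its *upper children*, the components of Y⁺. This forest depends only on f and the order. It does not depend on how gaps are chosen.

The initial blocks have depth 0. A block at depth d has at most ⌈n/2^d⌉ elements, so every large block has depth in {0, …, h − 1}.

**Lemma 12.** To each linear order we can assign a partial map α: X → X such that:

1. If x lies in a large block, then α(x) is defined and lies in every large block containing x.
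2. The image of α has at most n/h² elements.
3. Over all linear orders, at most 64^n N(f) different maps α occur.

*Proof.* Fix an order, and make all arbitrary choices below by a fixed rule. In this proof, "comparable" refers to ≼.

*Anchors.* If x lies in a large block, its *home* is the smallest large block containing it. For a large block Y, let own(Y) be the set of elements whose home is Y. This is the union of the small children of Y.

Every block has a connected comparability graph. So we can list own(Y) as follows.

- If Y has a large child, every listed element is comparable with an element of a large child of Y, or with an earlier listed element.
- If Y has no large child, the first listed element is called an *anchor*, and every later element is comparable with an earlier one.

Large blocks without large children are disjoint. So there are at most n/h² anchors.

*Two auxiliary orders.* For a large block Y, define a list σ⁺(Y) recursively by concatenating:

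1. the lists σ⁺ of its large lower children;
2. the lists σ⁺ of its large upper children;
3. the list own(Y).

Define σ⁻(Y) in the same way, but with upper children before lower children. Concatenate these lists over the large initial blocks, and append all remaining elements. This gives linear orders σ⁺ and σ⁻ on X.

*Pointers.* Let x have home Y and not be an anchor. By construction, some w ∈ Y is comparable with x and precedes x in both σ⁺ and σ⁻. Choose such a w, and define p(x) as follows.

- If w ≻ x, let p(x) be the σ⁺-first element of {z ∈ X : z ≻ x}.
- If w ≺ x, let p(x) be the σ⁻-first element of {z ∈ X : z ≺ x}.

We claim that p(x) ∈ Y. By symmetry, assume w ≻ x. Then p(x) is no later than w in σ⁺, so it precedes x. It therefore suffices to show that every z ≻ x outside Y follows x in σ⁺.

Such a z lies in the same initial block as x. Let Y′ be the smallest block containing both. It is a proper ancestor of Y, and x and z lie in different children of Y′.

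Comparable elements on the same side of the split of Y′ lie in the same child. So x and z are on different sides. Since x < z, the element x lies in a lower child and z lies in an upper child. The child containing x is large, because it contains Y. Whether the child containing z is large or small, z follows x in σ⁺. This proves the claim.

Thus either the home of p(x) is a proper descendant of Y, or p(x) precedes x in the list own(Y). Following the pointers from x therefore stays inside Y and ends at an anchor. Let α(x) be this anchor, and let α fix each anchor. Properties 1 and 2 follow.

*Counting.* There are N(f) choices for v, and v determines ≼.

Given ≼, apply Lemma 4 with t_i = 1 to the at most n nonempty sets {z : z ≻ x}. The tuple of their σ⁺-first elements takes at most $\binom{2n}{n}\le4^n$ values. The same bound holds for the σ⁻-first elements of the sets {z : z ≺ x}.

Finally, each element has one of four types: it has no home, it is an anchor, it points up, or it points down. These data determine p and α. So at most N(f) · 4^n · 4^n · 4^n maps occur. ∎

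### 5.4 The cost of step 2

Use the label set

$$\Lambda=\{1,\dots,\lfloor n/h^2\rfloor\}\times\{0,\dots,h-1\}\times\{-1,+1\}.$$

Its size k is at most 2n/h, so k log k = O(n).

For each map α from Lemma 12, number the elements of its image by a fixed rule. Let 𝓕 consist of all functions of the form

$$\varphi(x)=(\text{the number of }\alpha(x),\ d_x,\ s_x)\in\Lambda,$$

where α is any of these maps, and the depths d_x and signs s_x are arbitrary. Use the number 1 when α(x) is undefined.

This family can be computed in advance from f, and

$$\log|\mathcal F|\le\log N(f)+6n+n\log(2h).$$

Run the algorithm with the gap rule of Lemma 9 for 𝓕. We verify (∗) for the resulting run. Let α be the map assigned to the true order.

For a label (j, d, s), let Y be the large block of depth d that contains anchor number j, and put

$$c_{(j,d,s)}=q_Y+s/2.$$

If there is no such block, put c_{(j,d,s)} = 1/2.

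Suppose the last touch of x occurs while a block Y is being split. Let d_x be the depth of Y. Just before this touch, ℓ(x) ≤ q_Y ≤ u(x) by Lemma 8, and ℓ(x) < u(x). So we can choose a sign s_x with q_Y + s_x/2 ∈ J(x). For elements that are never touched, choose d_x and s_x arbitrarily. These choices define a function φ ∈ 𝓕.

For a touched element x and its block Y, Lemma 12 gives α(x) ∈ Y. Hence c_{φ(x)} = q_Y + s_x/2. The intervals of x only shrink, so this point lies in J(x) before every touch of x. Thus (∗) holds.

By Lemma 9, step 2 makes

$$O(n+k\log k+\log|\mathcal F|)=O(\log N(f)+n\log\log n)$$

touches, each costing at most two comparisons. This proves Theorem 2. ∎

### 5.5 Proof of Theorem 3

(a) Let f(A) be the number of input sets that meet A. This function is submodular, and v(x) is the number of sets whose minimum is x. By Lemma 4, v determines all the minima, and

$$\log N(f)\le\log\binom{m+n}{n}=O\big(n\log(2+m/n)\big).$$

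Theorem 2 gives the first bound, and Proposition 10 gives the second.

(b) Let f be the rank function of the matroid. Its greedy vector is the indicator vector of the minimum-weight basis, so N(f) ≤ 2^n. Apply Theorem 2 or Proposition 10, whichever gives the smaller bound.

(c) The order < extends a partial order P exactly when each x is the minimum of {y : y ≥_P x}. Apply (a) to these n sets. ∎

## 6. What remains open

Theorem 1 settles the comparison complexity of local sorting up to a constant factor. For set maxima with m close to n, a factor of log log n remains; we do not prove a linear bound in that range.

Our algorithms are efficient only in comparisons. As described, they use exhaustive search and exponentially many experts. We leave open whether the same comparison bounds can be achieved in polynomial time.
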